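\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[Hyperbolic surgeries along the Whitehead link]{On the asymptotic expansion of the Reshetikhin--Turaev invariants of all closed hyperbolic 3-manifolds obtained by surgery along the Whitehead link}
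\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Chen--Yang volume conjecture, with an asymptotic expansion to all orders, for every closed hyperbolic 3-manifold obtained by rational surgery along the Whitehead link. In particular it holds for every hyperbolic surgery along every twist knot. There is no condition on the slopes or on the volume. Numerical estimates of contours are replaced by Morse theory, volume rigidity and a maximum principle in the Fourier frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For odd $r$, let $RT_r(M)$ be the Reshetikhin--Turaev invariant of a closed oriented 3-manifold $M$ at $t=e^{4\pi i/r}$. Chen and Yang \cite{CY} predicted that it grows at the rate given by the complex volume.

\begin{conjecture}\label{conj}
If $M$ is hyperbolic, then as $r\to\infty$ through odd integers,
\[
\lim \frac{4\pi}{r}\log RT_r(M)=\Vol(M)+i\CS(M)\pmod{i\pi^2\Z}.
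\]
\end{conjecture}

Let $W(p_1/q_1,p_2/q_2)$ be the result of surgery along the Whitehead link. We take the chirality for which $+1$ surgery on one component turns the other into a trefoil. Up to orientation, the slopes $1/n$ on one component give the twist knot exteriors, $-1$ gives the figure-eight knot exterior, and $5$ gives its sister.

Ohtsuki \cite{Oht} proved the conjecture for integral surgeries along the figure-eight knot, and Wong and Yang \cite{WY} did so for rational ones. Chen and Zhu \cite{CZ} obtained the full expansion for integral $q$-surgery along the twist knot $\mathcal K_p$, provided $p\ge6$ and $q$ is at least a bound between $12$ and $27$ depending on $p$. Long fillings of twist knots are also treated in \cite{GMWY}. The results closest to ours are two recent papers of Chen and Zhu. In \cite{CZW} they give the expansion when $(p_\nu-2q_\nu)^2+4q_\nu^2\ge157$ for both $\nu=1,2$. In \cite{CZS} they give the leading term of $|RT_r|$ for all hyperbolic fillings of the sister. (Both papers use the mirror image of our link.) For fillings of fundamental shadow links see \cite{Shen,MWYY}.

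In this paper we treat all hyperbolic $W(p_1/q_1,p_2/q_2)$. The slopes $\infty$, $0$ and $2$ never occur in such a filling \cite{NR,MP}. Choose integers $\delta_\nu$ with $\delta_\nu q_\nu\equiv1 \pmod{p_\nu}$. For $v=(v_0,v_1,v_2)\in\C^3$ put
\begin{align*}
x_1&=\tfrac\pi4+\tfrac12(v_0+v_1+v_2),& x_2&=\tfrac\pi4+\tfrac12(v_0-v_1-v_2),\\
x_3&=\tfrac\pi4+\tfrac12(-v_0+v_1-v_2),& x_4&=\tfrac\pi4+\tfrac12(-v_0-v_1+v_2).
\end{align*}
Let $L(x)=-\int_0^x\log(2\sin s)\,ds$. For $m\in\R^2$ the potential function is
\begin{gather*}
V_m(v)=\Phi(v)+iQ_1(m_1,v_1)+iQ_2(m_2,v_2),\\
\Phi(v)=\sum_{j=1}^4L(x_j)+\frac i2(v_1^2+v_2^2-v_0^2),\qquad
Q_\nu(m,v)=\frac{-2q_\nu v^2+2\pi mv-\frac12\pi^2\delta_\nu m^2}{p_\nu}.
\end{gather*}
Proposition \ref{main} singles out a nondegenerate critical point $v^\circ$ of a branch of $V_{(1,1)}$. Evaluating at $v^\circ$, we set
\begin{equation}\label{omega}
\varsigma(M)=2V_{(1,1)}-\frac{i\pi^2}4,\qquad
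\omega(M)=\frac{8\prod_{\nu=1}^2\sin\big((2v_\nu-\pi\delta_\nu)/p_\nu\big)}
{\prod_{j=1}^4(2\sin x_j)^{1/4}\,\sqrt{p_1p_2\det\Hess V_{(1,1)}}},
\end{equation}
with any choice of the roots.

\begin{theorem}\label{thm}
Let $M=W(p_1/q_1,p_2/q_2)$ be hyperbolic. Then $\omega(M)\neq0$,
\begin{equation}\label{cvol}
\varsigma(M)\equiv\Vol(M)+i\CS(M)\pmod{i\pi^2\Z},
\end{equation}
and there are constants $\kappa_n(M)$ such that for every $d\ge0$, as $r\to\infty$ through odd integers,
\begin{equation}\label{expansion}
RT_r(M)=C_r\,\omega(M)\,e^{\frac r{4\pi}\varsigma(M)}
\left(1+\sum_{n=1}^d\kappa_n(M)\Big(\frac{4\pi i}r\Big)^n+O\Big(\frac1{r^{d+1}}\Big)\right).
\end{equation}
Here $|C_r|=1$ and $C_r^4$ is independent of $r$.
\end{theorem}

Reversing the orientation conjugates both $RT_r$ and the complex volume, and the Turaev--Viro invariant is $TV_r=|RT_r|^2$ \cite{Rob}. Hence:

\begin{corollary}
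Conjecture \ref{conj} holds for every closed hyperbolic 3-manifold obtained by rational surgery along the Whitehead link or along a twist knot. For these manifolds $\lim\frac{2\pi}r\log TV_r(M)=\Vol(M)$.
\end{corollary}

The conjecture for arbitrary closed hyperbolic manifolds is not addressed here.

Like \cite{Oht,WY,CZ}, we use Poisson summation and the saddle point method. Unlike them, we never locate the saddle point or exhibit a contour through it, and its tetrahedra need not be positively oriented. We first rewrite Habiro's formula so that its critical point equations are the gluing equations of four tetrahedra. Morse theory then bounds each Fourier coefficient by a critical value, in the spirit of \cite{Wit}. We regard this value as a function of a \emph{real} frequency $m$. It can have a local maximum in $m_\nu$ only where the $\nu$-th cusp is complete. At such points all four tetrahedra are positively oriented, and the concavity underlying the Casson--Rivin method \cite{FG} applies. Together with volume rigidity, this maximum principle shows both that the higher Fourier coefficients are smaller and that the geometric saddle point contributes to the first one.

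Section \ref{s2} collects notation. Section \ref{s3} derives the potential function, and Section \ref{s4} reduces $RT_r(M)$ to finitely many Fourier coefficients. Section \ref{s5} proves Theorem \ref{thm}. The geometric statements and the deformation argument that it uses are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Definition of the Reshetikhin--Turaev invariants}
Put
\[
N=\frac r{2\pi},\quad K=\frac{r-3}2,\quad \zeta=e^{2\pi i/r},\quad \{n\}=\zeta^n-\zeta^{-n},\quad \{n\}!=\prod_{k=1}^n\{k\},
\]
and $\qb nk=\{n\}\cdots\{n-k+1\}/\{k\}!$. We use the Kauffman bracket at $e^{\pi i/r}$ with the normalization of \cite{CZW}. Let $\eta_r=2\sin(2\pi/r)/\sqrt r$. Let $\Omega=\eta_r\sum_a\frac{\{a\}}{\{1\}}e_{a-1}$, summed over odd $0<a<r$, where the $e_n$ are the Chebyshev skein elements. If $M$ is given by a framed link of signature $\sigma$, then
\[
RT_r(M)=\eta_r\,e^{\pi i\sigma(\frac3r+\frac{r+1}4)}\langle\Omega,\dots,\Omega\rangle .
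\]
We write $\doteq$ for equality up to a factor $C_re^{ic/r}$, where $c\in\R$, $|C_r|=1$ and $C_r^4$ is independent of $r$. This factor never depends on a variable of summation or integration.

\subsection{Dilogarithm and Lobachevsky functions}
The principal branch of $L$ is holomorphic on $\C\setminus((-\infty,0]\cup[\pi,\infty))$, and $L(x+\pi)=L(x)\pm i\pi x$ for $\pm\im x>0$. Its real part is the continuous function
\begin{equation}\label{ell}
\ell(x)=\Big(\frac\pi2-\re x\Big)|\im x|+\frac12\im\mathrm{Li}_2\big(e^{2i\re x-2|\im x|}\big).
\end{equation}
On $\R$ this is the Lobachevsky function $\Lambda$, which is odd and $\pi$-periodic. With $D$ the Bloch--Wigner dilogarithm,
\begin{equation}\label{euler}
\frac{\partial\ell}{\partial\re x}=-\log|2\sin x|,\qquad
\ell-\im x\,\frac{\partial\ell}{\partial\im x}=\frac12D(e^{2ix}).
\end{equation}

\subsection{Quantum dilogarithm functions}
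We use Faddeev's quantum dilogarithm in the form of the double sine function $S$ with periods $1$ and $r/2$. Its poles are the points $-a-br/2$ and its zeros are the points $1+r/2+a+br/2$, for integers $a,b\ge0$. It satisfies $S(1)=\sqrt{2/r}$ and
\begin{equation}\label{S}
\begin{gathered}
S(z+1)=2\sin(z/N)S(z),\qquad S(z+r/2)=2\sin(\pi z)S(z),\\
S(z)S(1+r/2-z)=1,\qquad \{n\}!=i^nS(n+1)/S(1).
\end{gathered}
\end{equation}
Put $s(x)=1/S(Nx+\frac34)$.

\begin{lemma}\label{growth}
(1) On compact subsets of the domain of the principal branch of $L$, there is an expansion to all orders $s(x)\sim e^{NL(x)}(2\sin x)^{-1/4}(1+\sum_{n\ge1}a_n(x)N^{-n})$, with $a_n$ holomorphic.

(2) Uniformly for $z=O(N)$ with $\re z\le\frac r2+\frac34$, we have $|S(z)|^{-1}\le e^{N\ell(z/N)+o(N)}$.
\end{lemma}

\begin{proof}
In $0<\re x<\pi$, (1) is the standard expansion \cite{Oht,WY}. It extends horizontally by the first equation of \eqref{S} and the Euler--Maclaurin formula. For (2), use that equation to move $z$ to the middle of the strip, and compare the resulting sum of $\log|2\sin|$ with its integral, which is given by \eqref{euler}; compare \cite[(3.3)]{CZS}. From the left only an upper bound on the sines is needed. From the right their arguments stay at distance at least $1/(4N)$ from $\pi$.
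\end{proof}

\subsection{Saddle point method}
Let $V$ be holomorphic near a nondegenerate critical point $P\in\C^3$, and let $\Delta_P$ be a small descending 3-disc of $\re V$ through $P$. If $a_N\sim a+a_1N^{-1}+\cdots$ is holomorphic and $a(P)\ne0$, then
\begin{equation}\label{saddle}
\int_{\Delta_P}a_Ne^{NV}dv\sim\Big(\frac{2\pi}N\Big)^{3/2}\frac{a(P)\,e^{NV(P)}}{\sqrt{\det(-\Hess V(P))}}\Big(1+\sum_{n\ge1}c_nN^{-n}\Big);
\end{equation}
see \cite[Proposition 3.1 and Remark 3.2]{Oht}.

\section{Computations of the potential function}\label{s3}

\subsection{The sine transform of Habiro's formula}
By Habiro's formula \cite{Hab} (see \cite[(3.7)]{CZW} for the mirror image), the colored Jones polynomial of the zero-framed link in dimensions $a_1,a_2$ is
\[
J(a_1,a_2)=\frac1{\{1\}}\sum_{k=0}^K\zeta^{-k(k+3)/2}\frac{\{k\}!}{\{2k+1\}!}\prod_{\nu=1}^2\prod_{n=-k}^k\{a_\nu+n\}.
\]
As in \cite[(2.4)]{CZS}, the binomial theorem gives $\prod_{n=-k}^k\{a+n\}=\sum_{l=0}^k(-1)^{k-l}\qb{2k+1}{k-l}\{(2l+1)a\}$. Thus
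\[
J(a_1,a_2)=\frac1{\{1\}}\sum_{0\le l_1,l_2\le K}H(l)\,\{(2l_1+1)a_1\}\{(2l_2+1)a_2\},
\]
where
\[
H(l)=(-1)^{l_1+l_2}\sum_{k=\max l_\nu}^K\frac{\zeta^{-k(k+3)/2}\{k\}!\{2k+1\}!}{\prod_\nu\{k-l_\nu\}!\{k+l_\nu+1\}!}.
\]
Put $\beta_\nu=Nv_\nu=l_\nu+\frac12-\frac r4$, so that $\frac14\le|\beta_\nu|\le\frac r4-\frac12$. In this section a quantity is \emph{negligible} if it is $O(e^{\eps N})$ for every $\eps>0$, uniformly in $l$.

\begin{proposition}\label{state}
Let $E(v)=e^{\frac{iN}2(v_1^2+v_2^2-v_0^2)}\prod_{j=1}^4s(x_j)$. Up to a negligible error,
\[
H(l)\doteq\frac{e^{-\pi ir/16}}{4\pi}\int_{-\pi/2}^{\pi/2}E(v_0,v_1,v_2)\,dv_0 .
\]
\end{proposition}

The proof uses the residue theorem in the following form. Let $F$ be holomorphic on a rectangle symmetric about $\R$, whose vertical sides are at distance at least $\frac14$ from $n_0+\Z$. Let $C_\pm$ be the upper and lower halves of its boundary, oriented from left to right. The sum over the points of $n_0+\Z$ in the rectangle is
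\begin{equation}\label{AP}
\sum F(n)=\int_{C_-}F\,dn+\sum_\pm\int_{C_\pm}\frac{F(n)\,dn}{e^{\mp2\pi i(n-n_0)}-1}.
\end{equation}
The last two kernels are $O(e^{-2\pi|\im n|})$.

\subsection{Changing the summation lattice}

\begin{lemma}\label{shift}
Up to a negligible error, $H(l)\doteq\frac12G(l)$, where
\[
G(l)=\sum_{n=0}^{\min l_\nu}\frac{(-1)^n\zeta^{-n(n-1)/2}}{\{n\}!\{2n\}!}\prod_{\nu=1}^2\frac{\{l_\nu+n\}!}{\{l_\nu-n\}!}.
\]
\end{lemma}

\begin{proof}
Consider
\[
h(n)=\frac{e^{-\pi in/2-\pi i(n-1)^2/r}}{S(n+\frac12)S(2n)\prod_\nu S(\frac r4+1-n+\beta_\nu)S(\frac r4+1-n-\beta_\nu)}.
\]
Substitute $k=\frac{r-1}2-n$ in $H$. By \eqref{S},
\begin{gather*}
S(k+1)=1/S(n+\tfrac12),\qquad S(2k+2)=\pm2/S(2n),\\
S(k+l_\nu+2)=\pm2(-1)^{k+l_\nu}S(\tfrac r4+1-n+\beta_\nu),
\end{gather*}
with signs depending only on $r$. Also $k-l_\nu+1=\frac r4+1-n-\beta_\nu$, and $i^{-k}\zeta^{-k(k+3)/2}$ is the numerator of $h(n)$ up to $\doteq$. For $G$, use $S(\frac r2-l_\nu-n)=1/S(l_\nu+n+1)$ in $h(n+\frac12)$. We obtain
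\[
H(l)\doteq\frac1r\sum_{n\in\Z}h(n),\qquad G(l)\doteq\frac2r\sum_{n\in\Z+\frac12}h(n),
\]
where both sums run over $\frac14<n<\frac r2-\frac14$. The additional terms vanish because of poles of $S$. We compare these two sums.

Write $n/N=\alpha+iy$. By Lemma \ref{growth} and \eqref{ell}, on $\frac14\le\re n\le\frac r4$ we have
\begin{equation}\label{hbound}
N^{-1}\log|h(n)|\le\Big(\frac{3\pi}2-\alpha\Big)|y|+\Big(\frac\pi2+\alpha\Big)y+(\text{dilogarithms})+o(1).
\end{equation}
The dilogarithms are $O(e^{-2|y|})$. When $\alpha\in\frac\pi2\Z$ their sum is zero: the first two vanish and the other four cancel in pairs. The two explicit terms add up to at most $2\pi|y|$. Apply \eqref{AP} on a rectangle of height a large constant times $N$. For either lattice, the sum over $\frac14<n<\frac r4$ differs negligibly from $\int_{1/4}^{r/4}h$.

The terms with $n>\frac r4$ vanish unless both $\beta_\nu<0$ (for the lattice $\Z$) or both $\beta_\nu>0$ (for $\Z+\frac12$). In these cases $\frac r4+1-n-|\beta_\nu|\in\Z+\frac12$ on the lattice. Define $h^*$ from $h$ by adding $\frac r2$ to these two arguments of $S$ and replacing $S(2n)$ by $S(2n-\frac r2)$. By \eqref{S}, $h=\pm2h^*$ on the lattice, with a sign independent of $n$. The function $h^*$ is holomorphic on $\frac r4\le\re n\le\frac r2-\frac14$ and satisfies \eqref{hbound} there. For $y\le0$ the explicit terms now equal $(\pi-2\alpha)|y|\le0$. So all three integrals in \eqref{AP} are negligible.
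\end{proof}

\subsection{Reduction to four factorials}

\begin{lemma}\label{four}
With $t=l_1+l_2-d$,
\[
G(l)=\sum_{d=0}^{\min l_\nu}(-1)^d\zeta^{-l_1l_2+d(2t+1)}\frac{\{t\}!}{\{d\}!\{l_1-d\}!\{l_2-d\}!}.
\]
\end{lemma}

\begin{proof}
Apply the Vandermonde identity $\qb{A+B}C=\sum_k\zeta^{Bk-A(C-k)}\qb Ak\qb B{C-k}$ with $A=l_1-n$, $B=-l_1-n-1$, $C=l_2-n$ and $k=d-n$. It gives
\[
\frac1{\{2n\}!}\prod_\nu\frac{\{l_\nu+n\}!}{\{l_\nu-n\}!}
=\sum_{d=n}^{\min l_\nu}\frac{(-1)^{d-n}\zeta^{-l_1l_2+nt-(d-n)(n+1)}\{t+n\}!}{\{d-n\}!\{l_1-d\}!\{l_2-d\}!}.
\]
Insert this in $G$ and sum over $n$ first. With $q=\zeta^{-2}$ and $X=\zeta^{2t+2}$, the inner sum is
\[
\sum_{n=0}^d\qb dn\zeta^{n(t-d)+n(n+3)/2}\frac{\{t+n\}!}{\{t\}!}=\sum_{n=0}^d\binom dn_q\prod_{k=0}^{n-1}(X-q^k)=X^d,
\]
by Newton interpolation at $1,q,q^2,\dots$. Here $\binom dn_q$ is the Gaussian binomial coefficient.
\end{proof}

\begin{proof}[Proof of Proposition \ref{state}]
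Put $\beta_0=Nv_0=\frac r4-\frac12+d-t$. The four numbers $Nx_j+\frac34$ are then $d+1$, $\frac r2-t$, $l_1-d+1$ and $l_2-d+1$. Moreover
\[
-l_1l_2+d(2t+1)=\frac{\beta_1^2+\beta_2^2-\beta_0^2}2+\frac r2\Big(d+\frac14\Big)-\frac{r^2}{32}-\frac18 .
\]
So Lemma \ref{four} and \eqref{S} give $G(l)\doteq\frac2re^{-\pi ir/16}\sum_dE(v)$. Here $v_0<\frac\pi2$ runs through a lattice of step $2/N$.

First consider a term with $v_0=-\frac\pi2-2y$, $y\ge0$. Put $\sigma=\frac12(v_1+v_2)$ and $\sigma'=\frac12|v_1-v_2|$. Then $y\le\sigma$ because $x_1>0$, and $\sigma'\le\frac\pi2-\sigma$. The growth rate of this term is at most
\[
\Lambda(\sigma-y)-\Lambda(\sigma+y)+\Lambda(\tfrac\pi2+y+\sigma')+\Lambda(\tfrac\pi2+y-\sigma').
\]
The $\sigma'$-derivative is $\log|\cos(y-\sigma')/\cos(y+\sigma')|\ge0$, and the value at $\sigma'=\frac\pi2-\sigma$ is zero. So these terms are negligible.

The other terms form the sum over all lattice points with $-\frac r4+\frac12<\beta_0<\frac r4$, since $E$ vanishes at those with $d<0$ or $d>\min l_\nu$. Apply \eqref{AP} with $n=Nv_0/2$. For $v_0=\alpha+iy$, the growth rate of $E$ is at most $\frac\pi2|y|+\alpha y\le\pi|y|$ plus four dilogarithms. These cancel in pairs at $\alpha=\pm\frac\pi2$ and tend to zero as $|y|\to\infty$. The kernels are $O(e^{-\pi N|y|})$. Hence the sum differs negligibly from $\frac N2\int_{-\pi/2}^{\pi/2}E\,dv_0$. Now use Lemma \ref{shift}.
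\end{proof}

\section{Poisson summation formula}\label{s4}

On odd functions on $\Z/r$ define
\[
\mathsf Ff(a)=r^{-1/2}\sum_{a'}\sin(2\pi aa'/r)f(a'),\qquad \mathsf Tf(a)=(-1)^{a-1}e^{\pi i(a^2-1)/r}f(a).
\]
Both are unitary, and $\mathsf F$ is a real symmetric involution. Let $f_0(\pm1)=\pm\frac12$, and $f_0=0$ elsewhere. Present each surgery by a chain of unknots, using $p_\nu/q_\nu=n_k-1/(n_{k-1}-\cdots-1/n_1)$. Put $f_\nu=\mathsf T^{n_k}\mathsf F\cdots\mathsf T^{n_1}\mathsf Ff_0$. Evaluating the chains, as in \cite[Section 3]{CZW}, gives $RT_r(M)\doteq\eta_r\sum_{a\in(\Z/r)^2}f_1(a_1)f_2(a_2)J(a)$.

Apply $\mathsf F$ in both variables. For $b\in\Z+\frac12$ put $\mathsf k_\nu(b)=\sin(\pi b)\,\mathsf Ff_\nu(b+\frac r2)$, an even function bounded by $1$. Regard $H$ as a function of $b_\nu=2l_\nu+1-\frac r2=2Nv_\nu$, and extend it evenly in each variable. Then
\begin{equation}\label{RTsum}
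RT_r(M)\doteq\sqrt r\sum_{b_\nu\in\Z+\frac12,\ |b_\nu|<r/2}\mathsf k_1(b_1)\mathsf k_2(b_2)H(b).
\end{equation}
The two \emph{symmetries} $(v_0,v_\nu)\mapsto(-v_0,-v_\nu)$ permute the $x_j$ and preserve $E$. So Proposition \ref{state} holds at all points of this sum.

\begin{lemma}\label{poisson}
For a suitable $\delta_\nu$ with $\delta_\nu q_\nu\equiv1\pmod{p_\nu}$, and every smooth compactly supported $F$,
\[
\sum_b\mathsf k_\nu(b)F\Big(\frac b{2N}\Big)\doteq\frac{2N}{\sqrt{r|p_\nu|}}\sum_{m\ \mathrm{odd}}(-1)^{\frac{m-1}2}\int_\R F(v)\,e^{iNQ_\nu(m,v)}\sin\frac{2v-\pi\delta_\nu m}{p_\nu}\,dv .
\]
\end{lemma}

\begin{proof}
Send $f$ to the distribution $\sum_{b\in\Z+1/2}\sin(\pi b)f(b+\frac r2)[b]$, where $[b]$ is the Dirac mass. Up to $\doteq$, the operator $\mathsf T$ becomes multiplication by $e^{\pi ib^2/r}$. By Poisson summation, $\mathsf F$ becomes the Fourier transform on $\R$ with kernel $r^{-1/2}e^{2\pi ibb'/r}$. These two operators generate the metaplectic representation of $SL_2(\Z)$. Hence $\mathsf F\mathsf T^{n_k}\cdots\mathsf T^{n_1}\mathsf F$ has the kernel
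\[
(r|p_\nu|)^{-1/2}\exp\Big(-\frac{\pi i}{rp_\nu}\big(q_\nu b^2\mp2bb'+\delta_\nu b'^2\big)\Big)
\]
up to a fixed eighth root of unity. The congruence for $\delta_\nu$ expresses that the matrix has determinant one. The image of $f_0$ is $\pm\frac12\sum_{m\ \mathrm{odd}}(-1)^{(m-1)/2}([\frac{mr}2+1]-[\frac{mr}2-1])$. It is even, so we may take the upper sign in the kernel. Substitute $b=2Nv$ and $b'=\frac{mr}2\pm1$.
\end{proof}

We use these $\delta_\nu$ from now on. Another choice in Theorem \ref{thm} only changes $C_r$. Fix
\[
c_M=\tfrac12\Vol(M),\qquad \eps=c_M/5 .
\]
The function $\sum_j\Lambda(x_j)$ vanishes on the boundary of $[-\frac\pi2,\frac\pi2]^3$. Choose a slightly smaller cube $\Gamma=[-\frac\pi2+\eta,\frac\pi2-\eta]^3$ such that $\sum_j\Lambda(x_j)<\eps$ on the closed region between the two. Put
\[
E_m(v)=E(v)\prod_{\nu=1}^2e^{iNQ_\nu(m_\nu,v_\nu)}\sin\frac{2v_\nu-\pi\delta_\nu m_\nu}{p_\nu}.
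\]

\begin{proposition}\label{fourier}
There is $m_0$, independent of $r$, such that
\[
RT_r(M)\doteq\frac{8e^{-\pi ir/16}}{\sqrt{|p_1p_2|}}\Big(\frac N{2\pi}\Big)^{3/2}
\sum_{\substack{1\le m_1,m_2\le m_0\\ \mathrm{odd}}}(-1)^{\frac{m_1+m_2-2}2}\int_\Gamma E_m\,dv+O(e^{2\eps N}).
\]
\end{proposition}

\begin{proof}
In \eqref{RTsum} insert Proposition \ref{state} and restrict to $|v_0|\le\frac\pi2-\eta$. Multiply by $\chi(v_1)\chi(v_2)$, where $\chi$ is a smooth cutoff supported in $(-\frac\pi2,\frac\pi2)$ and equal to $1$ on $I=[-\frac\pi2+\eta,\frac\pi2-\eta]$. The error is $O(e^{2\eps N})$. Apply Lemma \ref{poisson} twice.

In the term indexed by $m$, integrate by parts twice in each $v_\nu$. This gives a factor $(m_1m_2)^{-2}$ at the cost of a power of $N$. If $|m_\nu|$ is large, replace $v_\nu\in I$ by the other three sides of a fixed thin rectangle, on the side where $e^{2\pi iNm_\nu v_\nu/p_\nu}$ decays. The growth rate is less than $\eps$ on the short sides and outside $I$. For $|m_\nu|>m_0$ it is also less than $\eps$ on the long side. So these terms contribute $O(e^{2\eps N})$ in total.

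In the remaining terms restrict the integral to $\Gamma$. By the symmetries, the four terms $(\pm m_1,\pm m_2)$ are equal, since the sine and $(-1)^{(m_\nu-1)/2}$ change sign together.
\end{proof}

\section{Asymptotic expansions}\label{s5}

\subsection{Preparations}
Let $X\subset\C^3$ be the complement of the hyperplanes $x_j\in\pi\Z$. Two branches of $\Phi$ at a point of $X$ differ by $2\pi i\sum n_jx_j$, with $n_j\in\Z$, plus an imaginary constant. Let $\widetilde X\to X$ be the covering whose sheets are the branches modulo constants. Then $dV_m$ and $f_m=\re V_m$ are single-valued on $\widetilde X$, and
\begin{equation}\label{tau}
f_m=f_{(0,0)}-m_1\tau_1-m_2\tau_2,\qquad \tau_\nu=2\pi\im v_\nu/p_\nu .
\end{equation}
We call $z_j=e^{2ix_j}$ the \emph{shapes} of a point. The point is \emph{positive} if all $\im z_j>0$. The following is proved in Section \ref{a1}.

\begin{proposition}\label{geom}
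Let $m\in\R^2$, and let $P\in\widetilde X$ be a critical point of $V_m$ with $f_m(P)>0$.
\begin{enumerate}
\item $f_m(P)=\frac12\sum_jD(z_j)$. For given $m$, only finitely many shape vectors occur with $f_m(P)\ge\eps$.
\item If $\tau_1(P)=0$, then $P$ is positive, $z_1=z_4$ and $z_2=z_3$. The same holds for $\tau_2$, with $z_3$ and $z_4$ exchanged.
\item If $m\in\Z^2$ and $\tau_1\tau_2(P)\ne0$, then $f_m(P)\le c_M$. We call $P$ \emph{geometric} if equality holds.
\item Geometric points are nondegenerate. For each pair of signs of $(\tau_1,\tau_2)$ they exist for some $m\in\Z^2$, and their shapes are determined by these signs.
\end{enumerate}
\end{proposition}

\subsection{Chains and their levels}
The function $s$ has rays of zeros and of poles. Along the zeros it is a sum of two exponentials, which may have to be deformed in different directions. To allow this, we use chains with rational functions as coefficients.

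Put $y_j=e^{2\pi i(Nx_j+3/4)}$, so that $y_1y_2y_3y_4=-1$. Let $\mathcal A=\Z[y_1^{\pm1},\dots,y_4^{\pm1}]/(y_1y_2y_3y_4+1)$, a Laurent polynomial ring in three variables. Define $\phi_k$ for $k\in\Z$ by $\phi_0=1$ and $\phi_k(y)=(1-(-1)^ky)\phi_{k-1}(y)$. By \eqref{S}, up to a constant of modulus one,
\begin{equation}\label{native}
s(x_j)\phi_k(y_j)=e^{i\pi kNx_j}s(x_j-k\pi).
\end{equation}
For $v\in\C^3$ put $k_j=\lfloor\re x_j/\pi\rfloor$ and $\phi_v=\prod_j\phi_{k_j}(y_j)$, and let
\[
\mathcal R_v=\phi_v\cdot\mathcal A\big[(1\pm y_j)^{-1}:\ \im x_j\ne0\big]\subset\operatorname{Frac}\mathcal A .
\]
For fixed $R$, the condition $R\in\mathcal R_v$ is open in $v$. It implies that $ER$ is holomorphic near $v$ for every $r$.

For $R\in\mathcal A$, let $\|R\|_v$ be the maximum of $-2\pi\sum n_j\im x_j$ over the monomials $y^n$ of $R$. It is additive under products, so it extends to fractions. The \emph{height} of $R\in\mathcal R_v$ is
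\[
\hgt_m(R,v)=\sum_j\ell(x_j)+\re\Big(V_m-\sum_jL(x_j)\Big)+\|R\|_v ,
\]
where the expression in parentheses is a polynomial. The height is continuous in $v$. By \eqref{native} and Lemma \ref{growth}, $|E_mR|\le e^{N\hgt_m(R,v)+o(N)}$ locally uniformly.

Expand each $(1\pm y_j)^{-1}$ in whichever of $y_j^{\pm1}$ is small. Then $R\in\mathcal R_v$ becomes a series in the terms $\phi_vy^n$, with integer coefficients and with finitely many terms above any given height. For $v\in X$ these terms correspond to the sheets of $\widetilde X$ over $v$. The height of a term is the value of $f_m$ on its sheet, and the height of $R$ is the largest height of a term that occurs.

Across a wall $\re x_j\in\pi\Z$, the function $\phi_v$ changes by a factor $1\pm y_j$. Keeping the larger term of this factor is analytic continuation. Hence the asymptotic expansion of $E_m\phi_vy^n$ is, up to sign, the analytic continuation to its sheet of the expansion of $E_m$ near $v=0$.

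Fix a tube $\mathcal B=\{|\im v|<\varrho\}$. A \emph{chain} is a finite sum of terms $\sigma\otimes R$, where $\sigma$ is a smooth singular simplex in $\mathcal B$ and $R\in\mathcal R_v$ for all $v\in\sigma$. We identify a chain with its barycentric subdivision, and put $\partial(\sigma\otimes R)=\partial\sigma\otimes R$. Let $\mathcal C$ be this complex; it does not depend on $r$ or $m$. Let $\mathcal C_c=\mathcal C_c^m$ be the subcomplex generated by the terms of height everywhere less than $c$. Put $\int_{\sigma\otimes R}E_m\,dv=\int_\sigma E_mR\,dv$. By Stokes' theorem this integral vanishes on boundaries. The following is proved in Section \ref{a3}.

\begin{proposition}\label{morse}
If $\varrho$ is large enough, the following holds for all $m\in\R^2$ and $c>\eps$. For $a<b$ sufficiently close to $c$,
\[
H_*(\mathcal C_b/\mathcal C_a)=\bigoplus_PH_P ,
\]
summed over the critical points $P\in\widetilde X$ with $a\le f_m(P)<b$. Each $H_P$ lies in degree $3$ and is represented by chains arbitrarily close to $P$. If $P$ is nondegenerate, then $H_P\cong\Z$ is generated by $\Delta_P$.

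Let $f_m(P)=c$, and let $U$ be a neighborhood of the image of $P$ in $\C^3$. If $a<c<b$ are close enough to $c$, a relative cycle of height less than $c$ over $U$ has zero component in $H_P$.
\end{proposition}

By the long exact sequences of triples,
\begin{equation}\label{conc}
H_k(\mathcal C_b/\mathcal C_a)=0\qquad(k\ne3,\ \eps<a<b\le\infty).
\end{equation}
In particular, $H_3(\mathcal C_b/\mathcal C_a)\to H_3(\mathcal C/\mathcal C_a)$ is injective.

A \emph{cycle} at $m$ will mean a 3-chain $Z$ with $\partial Z\in\mathcal C_{3\eps}^m$. Its \emph{level} is
\[
\lambda_m(Z)=\inf\{c\ge3\eps:\ Z\in\mathcal C^m_c+\partial\mathcal C\}.
\]
The level is continuous in $m$, because the $\tau_\nu$ are bounded on $\mathcal B$. It satisfies
\begin{equation}\label{bound}
\Big|\int_ZE_m\,dv\Big|\le e^{N\lambda_m(Z)+o(N)}.
\end{equation}
Suppose $c>3\eps$ and $\lambda_m(Z)\le c$. By the injectivity above, $Z$ has a well-defined component $Z_P\in H_P$ at each critical point of value $c$. Finitely many are nonzero, and all vanish if and only if $\lambda_m(Z)<c$. We call $P$ a \emph{leading point} of $Z$ if $Z_P\neq0$. Thus every cycle of level greater than $3\eps$ has a leading point.

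\begin{lemma}[Maximum principle]\label{max}
Let $P$ be a leading point of $Z$ at $m$, with $\tau_\nu(P)\ne0$. Obtain $m'$ from $m$ by replacing $m_\nu$ with $m_\nu-t\tau_\nu(P)$. Then $\lambda_{m'}(Z)>\lambda_m(Z)$ for all small $t>0$.
\end{lemma}

\begin{proof}
Put $c=\lambda_m(Z)$ and suppose $\lambda_{m'}(Z)\le c$. Then $Z$ is homologous to a chain with $\hgt_{m'}<c+t^2$. By \eqref{tau}, $\hgt_m=\hgt_{m'}-t\tau_\nu(P)\tau_\nu(v)$. So this chain has $\hgt_m<c+O(t)$ everywhere. For small $t$ it has $\hgt_m<c$ over a fixed neighborhood of the image of $P$. Proposition \ref{morse} gives $Z_P=0$, a contradiction.
\end{proof}

\subsection{Translates of the cube and dual planes}
We regard $\Gamma$ as the chain $\Gamma\otimes1$. This is allowed because $x_j<\pi$ on $\Gamma$, and it is a cycle at every $m$.

Let $k\in\Z^4$ with $\sum k_j=0$, and write the translation $x\mapsto x+\pi k$ as $v\mapsto v+\pi n$, with $n\in\Z^3$. For $l\in\Z^2$, let $g=(k,l)$ act on chains by
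\[
\sigma\otimes R(y)\longmapsto(\sigma+\pi n)\otimes R\big((-1)^ky\big)\,(y_1y_3)^{l_1}(y_1y_4)^{l_2}\prod_j\phi_{k_j}(y_j).
\]
Since $\phi_{k+k'}(y)=\phi_k(y)\phi_{k'}((-1)^ky)$, these maps are automorphisms of $\mathcal C$. Up to signs they form a group $\mathcal T\cong\Z^5$, which acts freely on $\widetilde X$. We have $\ell(x+k\pi)+\|\phi_k\|=\ell(x)-k\pi\im x$ and $\sum k_j\im x_j=n\cdot\im v$. It follows that
\begin{equation}\label{equiv}
\hgt_m\circ\, g=\hgt_{m+\mu(g)},\qquad \mu_\nu(g)=(p_\nu-2q_\nu)n_\nu+p_\nu l_\nu .
\end{equation}
Write $\partial_i=\partial/\partial v_i$. The action preserves the shapes, the $\tau_\nu$ and $\partial_0\Phi$. The monomials independent of $v_0$ are generated by $y_1y_3$ and $y_1y_4$. So $\mathcal T$ acts simply transitively on the points of $\widetilde X$ with given shapes and $\partial_0\Phi=0$.

Let $\mathcal P=\{\xi\in\R^3:0<x_j(\xi)<\frac\pi2\text{ for all }j\}$, a convex subset of $(-\frac\pi2,\frac\pi2)^3$. For $\xi\in\mathcal P$, let $\Pi_\xi$ be the plane $\{v\in\mathcal B:\re v=\xi\}$ on the principal sheet. Put $F(m,\xi)=\inf_{\Pi_\xi}f_m$. We have $\re L''(x)=-\re\cot x<0$ for $0<\re x<\frac\pi2$. So $f_m$ is strictly convex on $\Pi_\xi$, and it is concave in $(m,\re v)$ for fixed $\im v$. In particular $F$ is continuous and concave.

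Let $Z$ be a cycle at $m$, and suppose $F(m+\mu(g),\xi)>3\eps$. Near $g\Pi_\xi$, the coefficients of $Z$ on the sheet of $g\Pi_\xi$ form an integral chain whose boundary misses $g\Pi_\xi$. Let $\langle Z,g\Pi_\xi\rangle$ be the intersection number. It is locally constant in $\xi$. It vanishes on boundaries and on chains of height less than $F(m+\mu(g),\xi)$.

The point $\xi$ is interior to $\Gamma$, because $\sum\Lambda(x_j(\xi))\ge F>3\eps$. Distinct translates of $(-\frac\pi2,\frac\pi2)^3$ are disjoint. So with suitable orientations
\begin{equation}\label{dual}
\langle g'\Gamma,g\Pi_\xi\rangle=\begin{cases}1,&g'=g,\\0,&g'\ne g.\end{cases}
\end{equation}

\begin{lemma}\label{positive}
Let $P$ be a positive critical point of $V_m$ with $f_m(P)>3\eps$. Then $P$ is nondegenerate. It lies on a plane $g\Pi_\xi$, on which it is the unique minimum of $f_m$. If $\lambda_m(Z)\le f_m(P)$, then $Z_P=\pm\langle Z,g\Pi_\xi\rangle$.
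\end{lemma}

\begin{proof}
Choose $k_j$ with $0<\re x_j-\pi k_j<\frac\pi2$. These four numbers add up to a multiple of $\pi$, which must be $\pi$. So $\sum k_j=0$, and after a translation $\re v\in\mathcal P$. On the principal sheet,
\[
2\im\partial_0\Phi=\arg(1-z_3)+\arg(1-z_4)-\arg(1-z_1)-\arg(1-z_2)\in(-2\pi,2\pi),
\]
by \eqref{derivs} below. A change of sheet changes $\partial_0\Phi$ by a multiple of $i\pi$. Since $\partial_0\Phi(P)=0$, the sheet of $P$ differs from the principal one by a monomial independent of $v_0$. Hence $P\in g\Pi_\xi$ for some $g$ and $\xi$.

The real part of the Hessian is negative definite. So $P$ is nondegenerate and is the unique minimum on the plane. The plane meets $\Delta_P$ once, transversally. It misses lower chains, and it misses small chains at other critical points of the same value. The last assertion now follows from Proposition \ref{morse}.
\end{proof}

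\subsection{The case $m\neq(1,1)$}
Put $\lambda(m)=\lambda_m(\Gamma)$. It is even in each variable by the symmetries, and $\lambda_m(g\Gamma)=\lambda(m+\mu(g))$.

\begin{proposition}\label{mono}
As long as it exceeds $3\eps$, the function $\lambda$ is strictly decreasing in each $|m_\nu|$. Every leading point $P$ of $\Gamma$ at $m$ satisfies $\operatorname{sign}\tau_\nu(P)=\operatorname{sign}m_\nu$. If $m_1,m_2$ are positive integers, then $\lambda(m)\le c_M$, and the inequality is strict unless $m=(1,1)$.
\end{proposition}

\begin{proof}
Take $\nu=1$. Let $P$ be a leading point with $\tau_1(P)=0$. By Proposition \ref{geom}(2) it is positive. By Lemma \ref{positive} and \eqref{dual} it lies on the principal sheet over $\mathcal P$. There the equalities $z_1=z_4$ and $z_2=z_3$ give $v_0=v_1=0$. So $P$ is fixed by a symmetry, and $\partial_1\Phi(P)=0$. The equation $\partial_1V_m=0$ then gives $m_1=0$.

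By Lemma \ref{max}, it follows that $m_1\mapsto\lambda(m)$ has no local maximum greater than $3\eps$ at any $m_1\neq0$. For large $|m_1|$, a small imaginary shift of $v_1$ as in Proposition \ref{fourier} shows that $\lambda(m)=3\eps$. Suppose $0\le m_1<m_1'$, $\lambda(m_1',m_2)>3\eps$ and $\lambda(m_1,m_2)\le\lambda(m_1',m_2)$. Then the maximum over $[m_1,\infty)$ is attained at an interior point, which is impossible. This proves the monotonicity.

The assertion on signs follows from the first paragraph, the monotonicity and Lemma \ref{max}. Proposition \ref{geom}(3) now gives $\lambda(1,1)\le c_M$, and monotonicity gives the rest.
\end{proof}

\subsection{The contribution of $m=(1,1)$}

\begin{proposition}\label{main}
We have $\lambda(1,1)=c_M$. At $m=(1,1)$ the cycle $\Gamma$ has exactly one leading point $v^\circ$. It is geometric, and $\Gamma_{v^\circ}=\pm1$.
\end{proposition}

\begin{proof}
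Choose a geometric point $P$ with $\tau_1,\tau_2>0$, critical for some $m^0\in\Z^2$. Put $m(t)=m^0-(t,0)$ for $0\le t\le1$. We will compare $\Delta_P$ with a combination of translates of $\Gamma$.

\emph{Step 1: a family of cycles.}
The boundary of $\Delta_P$ has height less than $c_M$. By \eqref{conc} with $k=2$, we can add to $\Delta_P$ a chain of height less than $c_M$ so that the boundary has height less than $2\eps$. The resulting cycle $T_0$ has level $c_M$ at $m^0$. Its only leading point is $P$, with component $1$.

Divide $[0,1]$ into finitely many intervals, on each of which all heights vary by less than $\eps$. Keep the chain fixed on an interval. At its end the boundary has height less than $3\eps$. By \eqref{conc}, adding a chain of height less than $3\eps$ brings the boundary below $2\eps$ again. This defines cycles $T_t$ at $m(t)$. The added chains change neither levels nor intersection numbers at the moment they are added.

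\emph{Step 2: removing the positive points.}
For $g\in\mathcal T$, the set of $(t,\xi)\in[0,1]\times\mathcal P$ with $F(m(t)+\mu(g),\xi)>3\eps$ is convex. The number $\langle T_t,g\Pi_\xi\rangle$ is locally constant on it, so it has a single value $n_g$. Put $n_g=0$ if the set is empty. Only finitely many $n_g$ are nonzero, because the $T_t$ involve finitely many compact simplices, each with finitely many terms above height $3\eps$. Define
\[
Z_t=T_t-\sum_gn_g\,g\Gamma .
\]
By \eqref{dual} and Lemma \ref{positive}, $Z_t$ has no positive leading point. By Proposition \ref{geom}(2), all its leading points have $\tau_1\tau_2\ne0$.

The function $t\mapsto\lambda_{m(t)}(Z_t)$ is continuous. It is at most $c_M$ at $t=0$ and $t=1$, by Proposition \ref{geom}(3). It has no interior local maximum above $3\eps$, by Lemma \ref{max}. So it is at most $c_M$ throughout. Applying Lemma \ref{max} at $t=0$, we conclude that $(Z_0)_{P'}=0$ for every critical point $P'$ of $V_{m^0}$ with value $c_M$ and $\tau_1(P')>0$.

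\emph{Step 3: comparing components.}
If $n_g\neq0$, then $\lambda_{m^0}(g\Gamma)\le c_M$. Otherwise a leading point of $g\Gamma$ would be positive, by Proposition \ref{geom}. By Lemma \ref{positive} and \eqref{dual} it would lie on a plane $g\Pi_\xi$ with $F(m^0+\mu(g),\xi)>c_M$. Since $T_0$ has level $c_M$, this would give $n_g=0$.

We may therefore take components term by term. For every critical point $P'$ of $V_{m^0}$ with the same shapes as $P$,
\begin{equation}\label{unit}
\sum_gn_g\,(g\Gamma)_{P'}=\begin{cases}1,&P'=P,\\0,&P'\neq P.\end{cases}
\end{equation}
If $(g\Gamma)_{P'}\ne0$, then $g^{-1}P'$ is a leading point of $\Gamma$ at $m^0+\mu(g)\in\Z^2$, with value $c_M$ and $\tau_1,\tau_2>0$. By Proposition \ref{mono}, $m^0+\mu(g)=(1,1)$. Taking $P'=P$ in \eqref{unit}, we get $\lambda(1,1)=c_M$.

By Propositions \ref{mono} and \ref{geom}(4), all leading points of $\Gamma$ at $(1,1)$ are geometric and have the shapes of $P$. They form a finite subset of one orbit of $\ker\mu$. The elements $g$ with $n_g\neq0$ and $m^0+\mu(g)=(1,1)$ form a finite subset of one coset of $\ker\mu$. Order the free abelian group $\ker\mu$ lexicographically, and use this to order both sets.

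The largest $g$ applied to the largest leading point gives a point $P'$ at which the sum in \eqref{unit} has exactly one nonzero term. The same holds for the two smallest. Both points must be $P$. So each set has one element, and $n_g\Gamma_{v^\circ}=\pm1$.
\end{proof}

\subsection{Final proof}

\begin{proof}[Proof of Theorem \ref{thm}]
By \eqref{bound} and Proposition \ref{mono}, the finitely many terms $m\ne(1,1)$ in Proposition \ref{fourier} are $O(e^{Nc})$ for some $c<c_M$. By Proposition \ref{main}, at $m=(1,1)$ the chain $\Gamma$ is homologous to $\pm\Delta_{v^\circ}$ plus a chain of height less than $c_M$. On $\Delta_{v^\circ}$ the integrand is
\[
\pm e^{NV_{(1,1)}}\prod_j(2\sin x_j)^{-1/4}\prod_\nu\sin\frac{2v_\nu-\pi\delta_\nu}{p_\nu}\,\big(1+O(N^{-1})\big),
\]
with an expansion to all orders. The last two sines do not vanish at $v^\circ$, because $\im v^\circ_\nu\ne0$. So $\omega(M)\ne0$. Formula \eqref{saddle} now gives \eqref{expansion}, after the factor $e^{ic/r}$ hidden in $\doteq$ is absorbed into the series. We have $\re\varsigma(M)=2c_M=\Vol(M)$. The imaginary part of \eqref{cvol} is established in Section \ref{a2}.
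\end{proof}

\section{Appendices}\label{s6}

\subsection{Geometry of the critical points}\label{a1}
Put
\[
U_1=\frac{1-z_4}{1-z_1},\quad U_2=\frac{1-z_3}{1-z_1},\quad Y_1=e^{2iv_1}=-z_1z_3,\quad Y_2=e^{2iv_2}=-z_1z_4 .
\]
Differentiation gives, on every sheet,
\begin{equation}\label{derivs}
e^{2\partial_0\Phi}=\frac{(1-z_3)(1-z_4)}{(1-z_1)(1-z_2)},\qquad e^{(\partial_0+\partial_\nu)\Phi}=U_\nu Y_\nu .
\end{equation}
So the shapes of a critical point of $V_m$ satisfy
\begin{gather}
z_1z_2z_3z_4=1,\qquad(1-z_1)(1-z_2)=(1-z_3)(1-z_4),\label{glue}\\
(U_\nu Y_\nu)^{p_\nu}(Y_\nu^{-2})^{q_\nu}=e^{-2\pi im_\nu}.\label{fill}
\end{gather}
Conversely, a solution of \eqref{glue} and \eqref{fill} in $(\C\setminus\{0,1\})^4$ lifts to a sheet with $\partial_0\Phi=0$. This lift is a critical point of $V_{m'}$ for some $m'\in m+\Z^2$.

The equations \eqref{glue} are the gluing equations of the Neumann--Reid triangulation of the Whitehead link complement \cite{NR}; see \cite[Section 6.1]{CZ}, with $(x,w,y,z)=(z_1,z_2,z_3,z_4)$. In our chirality, the holonomies of the $\nu$-th meridian and longitude have derivatives $U_\nu Y_\nu$ and $Y_\nu^{-2}$. The complete structure is $(i,i,i,i)$. The two symmetries generate a Klein four-group, which permutes the shapes transitively.

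Let $\gamma=(\re\partial_iV_m)_{i=0,1,2}$. By \eqref{derivs} it depends only on the shapes, and not on the sheet or on $m$.

\begin{lemma}\label{compact}
Suppose the shape vectors of a sequence in $X$ leave every compact subset of $(\C\setminus\{0,1\})^4$, while $\gamma$ stays bounded. Then $\sum_jD(z_j)\to0$.
\end{lemma}

\begin{proof}
Normalize the vector $(\log|z_j|,\log|1-z_j|)_j$ to have length one, and let $(a_j,b_j)_j$ be a subsequential limit. Each $(a_j,b_j)$ lies on one of the rays $\{a\le0=b\}$, $\{b\le0=a\}$, $\{a=b\ge0\}$. Put $\theta_\nu=1-2q_\nu/p_\nu$, which is nonzero because the slope is not $2$. Since $\gamma$ is bounded,
\[
\sum a_j=0,\quad b_1+b_2=b_3+b_4,\quad b_1-b_4=\theta_1(a_1+a_3),\quad b_1-b_3=\theta_2(a_1+a_4).
\]
We claim that no $(a_j,b_j)$ is zero. By symmetry, suppose $(a_1,b_1)=0$. Then
\[
b_4=-\theta_1a_3,\quad b_3=-\theta_2a_4,\quad a_2=-a_3-a_4,\quad b_2=b_3+b_4 .
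\]
If $a_3=a_4=0$, the whole vector vanishes. If $a_3=0\neq a_4$, then $b_4=0\ne b_3$. So $a_4<0$ and $b_3<0$, and $a_2>0>b_2$, which is impossible. The case $a_4=0\ne a_3$ is the same. If $a_3a_4\neq0$, then $b_3b_4\ne0$, so both pairs lie on the third ray. Then $a_2<0<b_2$, which is also impossible.

Hence along the subsequence every $z_j$ tends to $0$, $1$ or $\infty$, where $D$ vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geom}]
(1) On each sheet, $f_m-\sum\ell(x_j)$ is positively homogeneous of degree one in $\im v$. So \eqref{euler} gives $f_m(P)=\frac12\sum D(z_j)$. A holomorphic function is locally constant on its critical set. Hence $\sum D(z_j)$ is locally constant on the affine variety defined by \eqref{glue} and \eqref{fill}. The part where it is at least $2\eps$ is compact by Lemma \ref{compact}, and is therefore finite.

(2) Write $U=U_1$ and $Y=Y_1$. The gluing equations give
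\begin{equation}\label{solve}
\begin{gathered}
1-z_4=U(1-z_1),\qquad 1-z_2=U(1-z_3),\qquad z_1z_3=-Y,\\
U(1-U)(z_1+z_3)=U^2Y-Y^{-1}-(1-U)^2 .
\end{gathered}
\end{equation}
If $U\ne1$, then $(U,Y)$ determines the unordered pair $\{z_1,z_3\}$.

Suppose $\tau_1=0$. Then $|Y|=1$, and $|U|=1$ by \eqref{fill}. The two solutions $(z_4,z_3,z_2,z_1)$ and $(\bar z_1,\bar z_2,\bar z_3,\bar z_4)$ both have the data $(U^{-1},Y^{-1})$. If $U\neq1$, it follows that $\{z_4,z_2\}=\{\bar z_1,\bar z_3\}$. Then $\sum D(z_j)=0$, contrary to hypothesis. So $U=1$, which gives $z_4=z_1$ and $z_2=z_3=\pm1/z_1$. The plus sign again gives $\sum D(z_j)=0$. With the minus sign all $\im z_j$ have the same sign, which must be positive.

(3) The solution defines a representation $\rho$ of the link group in $PSL_2(\C)$. The longitudes are loxodromic, since $|Y_\nu|\ne1$. Each filling curve commutes with a longitude and has derivative $1$, so its image is trivial. Hence $\rho$ factors through $\pi_1(M)$, and its volume is $\sum D(z_j)$ \cite{Dun,Fra}. By the Gromov--Thurston--Goldman rigidity theorem \cite[Theorem 6.1]{Dun}, this is at most $\Vol(M)$. Equality holds only if $\rho$ is conjugate to the holonomy of $M$.

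(4) Let $\rho_0$ be the holonomy of $M$, viewed on the link group. This group is generated by one meridian of each component, so neither has trivial image. Since $\pi_1(M)$ is torsion free, each peripheral subgroup has infinite cyclic loxodromic image, with kernel generated by the filling curve. In particular the slopes $\infty$, $0$ and $2$ have loxodromic images.

The irreducible $SL_2(\C)$-characters of the Whitehead link lie on one irreducible surface \cite{Lan}, and $\rho_0$ lifts to $SL_2(\C)$. Let $\mathcal V$ be the component of \eqref{glue} through the complete structure. Its characters form a two-dimensional constructible, hence dense, subset of the image of that surface among $PSL_2(\C)$-characters. Choose points of $\mathcal V$ whose characters converge to that of $\rho_0$.

The derivatives for the slopes $\infty,0,2$ are $UY$, $Y^{-2}$ and $U^2$. So along a subsequence $(U,Y)$ converges in $(\C^*)^2$, and none of $|UY|$, $|Y|$, $|U|$ tends to $1$. By \eqref{solve}, a further subsequence of the shapes converges in $(\C^*)^4$. No limit shape is $1$. For example, $z_1=1$ forces $z_4=1$, $z_3=-Y$ and $z_2=-1/Y$, whence $(1+Y)(UY-1)=0$. The other cases are the same.

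The limit is thus a solution with holonomy $\rho_0$. Conjugating it if necessary, we get a geometric point. The symmetries produce all four pairs of signs. By (3), the shapes of a geometric point are the cross-ratios determined by $\rho_0$ and a choice of one of the two fixed points for each cusp. So there are no others.

Finally, a vector in the kernel of the Hessian is a first-order solution of \eqref{glue} and \eqref{fill}. It gives a first-order deformation of $\rho_0$ in which the filling curves stay trivial. This deformation is trivial, because $H^1(M;\operatorname{Ad}\rho_0)=0$ by Weil's theorem \cite{Weil}. Hence $dU=dY=0$. By \eqref{solve}, $z_1+z_3$ and $z_1z_3$ are stationary. We have $z_1\ne z_3$ because $U_2\ne1$. So all the shapes are stationary, and the vector is zero.
\end{proof}

\subsection{The critical value gives the complex volume}\label{a2}
Define $q'_\nu$ by $\delta_\nu q_\nu-p_\nu q_\nu'=1$. On the surface $\partial_0\Phi=0$ put
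\[
u_\nu=\tfrac i2\partial_\nu\Phi,\qquad A_\nu=p_\nu u_\nu+2q_\nu v_\nu,\qquad B_\nu=\delta_\nu u_\nu+2q'_\nu v_\nu .
\]
The filling curve and a dual curve have derivatives $e^{-2iA_\nu}$ and $e^{-2iB_\nu}$. A point of the surface is critical for $V_m$ exactly when $A=\pi m$. Substituting $m=A/\pi$ in $V_m$ gives
\[
\Psi=\Phi+i\sum_\nu\big(2u_\nu v_\nu-\tfrac12\delta_\nu p_\nu u_\nu^2-2\delta_\nu q_\nu u_\nu v_\nu-2q_\nu q_\nu'v_\nu^2\big),\qquad d\Psi=-i\sum_\nu B_\nu\,dA_\nu .
\]

Where $A\in\pi\Z^2$, the value of $\Psi$ modulo $\frac{i\pi^2}2\Z$ depends only on the shapes. To see this, use $L(x+\pi)=L(x)\pm i\pi x$. A translation $v\mapsto v+\pi n$ preserving the shapes, combined with a change of branch, adds to $\Phi$ a constant in $\frac{i\pi^2}2\Z$ and a form $i\pi\sum e_iv_i$. The integers $e_i$ have equal parity. To stay on the surface we need $e_0=0$, so $e_\nu=-2k_\nu$, and $u_\nu$ increases by $\pi k_\nu$. This shift of $u_\nu$ changes $\Psi$ by $-i\pi\delta_\nu k_\nu(A_\nu+\frac\pi2p_\nu k_\nu)$. The shift of $v_\nu$ changes it by $-2\pi in_\nu q_\nu'(A_\nu+\pi q_\nu n_\nu)$. Both lie in $\frac{i\pi^2}2\Z$.

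We may therefore compute $\varsigma(M)$ modulo $i\pi^2\Z$ along a path in $\mathcal V$ from the complete structure $v=0$ to the geometric shapes:
\[
\varsigma(M)\equiv2\Phi(0)-\frac{i\pi^2}4-2i\sum_\nu\int B_\nu\,dA_\nu .
\]
We now use the variation formula for the Chern--Simons invariant of flat connections \cite{KK} (see \cite{Mar} for $PSL_2(\C)$), which near the complete structure is Yoshida's formula \cite{Yos}. It says that, along such a path, the complex volume of the filled manifold equals that of the link complement plus $-2i\sum_\nu\int B_\nu\,dA_\nu$, modulo $i\pi^2\Z$. Hence $\im\varsigma(M)\equiv\pm\CS(M)+c_0\pmod{\pi^2}$, where the sign reflects orientation conventions, and neither it nor $c_0$ depends on the slopes.

We follow the conventions of \cite{Oht}. Theorem 1.1 there gives an expansion of the form \eqref{expansion}, with exponent $\Vol+i\CS$, for the hyperbolic integral surgeries $W(-1,p)$ along the figure-eight knot. Our proof of \eqref{expansion} did not use \eqref{cvol}. Comparing fourth powers of the two expansions gives \eqref{cvol} for these manifolds. By the last displayed formula, $\im\varsigma(W(-1,p))$ is a constant minus $\pi^2/p+O(p^{-2})$, so it takes infinitely many values. Therefore the sign is $+$ and $c_0\equiv0$. This proves \eqref{cvol}.

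\subsection{Proof of Proposition \ref{morse}}\label{a3}
By Lemma \ref{compact}, we can choose $\varrho$ so that every point of $X$ with $|\im v|\ge\varrho$ has $\gamma\neq0$ or $\sum D(z_j)<\eps$. Then all critical points of value at least $\eps$ lie over $\mathcal B$. Let $\Sigma\subset\overline{\mathcal B}$ be the union of $\partial\mathcal B$ and the hyperplanes $x_j\in\pi\Z$. It is compact modulo the translations in $\mathcal T$.

\emph{Step 1: descent near $\Sigma$.}
By \eqref{euler}, two kinds of vector fields act on all heights in a controlled way.
\begin{itemize}
\item A constant real field $e$ changes $\hgt_m(R,\cdot)$ at the rate $\gamma\cdot e$. On $\overline{\mathcal B}$ this is $-\sum_jdx_j(e)\log|2\sin x_j|+O(1)$.
\item The radial field, which fixes $\re v$ and moves $\im v$ with velocity $-\im v$, changes it at the rate $-\hgt_m+\frac12\sum D(z_j)$. Here we use that $\|R\|_v$ is homogeneous in $\im v$.
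\end{itemize}
Near a point of $\Sigma$ with $\sum D(z_j)<\eps$, use the radial field. This covers the points where all four $x_j$ lie in $\pi\Z$. Near any other point of a hyperplane, use a real field $e$ with $dx_j(e)<0$ whenever $x_j\in\pi\Z$. It exists because any three $dx_j$ are independent, and its rate tends to $-\infty$ at the point. Near the remaining points of $\partial\mathcal B$, use $e=-\gamma$.

Take each neighborhood so small that it meets only the hyperplanes through its center. A periodic partition of unity then gives a bounded smooth field $\mathbf w$, supported near $\Sigma$, with the following properties. It does not increase any height that is at least $\eps$. On a neighborhood $\Sigma'$ of $\Sigma$, it decreases such heights at a rate at least $\kappa>0$. It vanishes near the critical points of value greater than $\eps$.

The forward flow of $\mathbf w$ preserves $\mathcal B$ and the signs of the $\im x_j$. It never carries a real $x_j$ from the left to a point of $\pi\Z$. Since $\phi_k\in\phi_{k-1}\mathcal A$, the modules $\mathcal R_v$ only grow along flow lines. So the flow acts on chains, and the prism construction gives a chain homotopy to the identity.

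Choose a smooth periodic function $0\le\psi\le1$, supported in $\Sigma'$ and equal to $1$ near $\Sigma$. Let $\eps<a<b$ and $\theta=b-a$. Let $\mathcal C'$ be generated by the terms with $\hgt_m+\theta\psi<b$, so that $\mathcal C_a\subset\mathcal C'\subset\mathcal C_b$. For small $\theta$, the field $\mathbf w$ decreases $\hgt_m+\theta\psi$ at a rate at least $\kappa/2$ wherever $\psi>0$ and $\hgt_m\ge\eps$. So the flow preserves all three complexes and carries $\mathcal C_b$ into $\mathcal C'$ in bounded time. Thus
\[
H_*(\mathcal C_b/\mathcal C_a)=H_*(\mathcal C'/\mathcal C_a).
\]

\emph{Step 2: passing to $\widetilde X$.}
Consider the group
\[
\{R\in\mathcal R_v:\hgt_m<b-\theta\psi\}\big/\{R\in\mathcal R_v:\hgt_m<a\}.
\]
It is zero where $\psi=1$. Elsewhere it is free on the terms $\phi_vy^n$ whose sheets satisfy $a\le f_m<b-\theta\psi$.

Near the closure of $\{\psi<1\}$, the walls $\re x_j\in\pi\Z$ are met only where $|\im x_j|\ge\eta'$, for a fixed $\eta'>0$. There the two terms of $1\pm y_j$ differ in height by at least $2\pi\eta'$. If $\theta<2\pi\eta'$, the smaller term disappears in the quotient. So the bases on the two sides of a wall agree up to sign, according to analytic continuation. These signs define a local system of rank one on $\widetilde X$.

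Since chains can be subdivided, we may compare them simplex by simplex in evenly covered neighborhoods. This identifies $\mathcal C'/\mathcal C_a$ with the relative singular complex, taken modulo subdivision and with these coefficients, of the pair
\[
\big(\{f_m+\theta\psi<b\},\ \{f_m<a\}\big)
\]
in the part of $\widetilde X$ over $\mathcal B$.

\emph{Step 3: ordinary Morse theory.}
The group $\ker\mu$ preserves $f_m$, and its translations have finite index among those of $\mathcal T$. The values of $dV_m$ on the sheets over a point form a coset of a lattice. So the subset $\{|df_m|\le1\}$ over the closure of $\{\psi<1\}$ is compact modulo $\ker\mu$. This is the Palais--Smale condition modulo $\ker\mu$. By Proposition \ref{geom}(1), the critical points of value at least $\eps$ are isolated and form finitely many orbits. We may assume that $[a,b]$ contains no critical value other than possibly $c$.

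Where $\psi>0$ and $f_m\ge\eps$, we have $|df_m|\ge\kappa/\sup|\mathbf w|$. So for small $\theta$ the downward gradient flow of $f_m$, normalized to bounded speed, also decreases $f_m+\theta\psi$. A trajectory starting in $\{f_m+\theta\psi<b\}$ thus stays over $\{\psi<1\}$ until $f_m<a$. The usual deformation and excision identify the homology of the pair with the direct sum of the local groups $H_P$.

The group $H_P$ is the reduced homology of the Milnor fiber of $V_m$ at $P$, shifted up by one degree. This fiber is homotopy equivalent to a bouquet of 2-spheres \cite{Mil}. So $H_P$ lies in degree $3$, and in the nondegenerate case it is generated by $\Delta_P$.

For the last assertion, shrink $U$ so that $\mathbf w=0$ on it. For $b$ close to $c$, all points of $\{f_m<b\}$ that flow into $P$ lie over $U$, and they have $f_m\ge c$. A relative cycle of height less than $c$ over $U$ misses these points. Its component in $H_P$ therefore vanishes. \qed

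\end{document}
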